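\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\bfa{{\mathbf a}}\def\bfc{{\mathbf c}}\def\bfh{{\mathbf h}}
\def\bft{{\mathbf t}}\def\bfx{{\mathbf x}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfbet{{\boldsymbol\beta}}
\def\bfxi{{\boldsymbol\xi}}\def\bfome{{\boldsymbol\omega}}
\def\calA{{\mathcal A}}\def\calC{{\mathcal C}}
\def\dbN{{\mathbb N}}\def\dbQ{{\mathbb Q}}\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\grJ{{\mathfrak J}}\def\grP{{\mathfrak P}}\def\grp{{\mathfrak p}}\def\grS{{\mathfrak S}}
\def\alp{\alpha}\def\bet{\beta}\def\gam{\gamma}\def\del{\delta}
\def\lam{\lambda}\def\sig{\sigma}\def\tet{\theta}\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}\def\d{{\,{\rm d}}}

\begin{document}
\title[Systems of diagonal quartic forms]{Systems of diagonal quartic forms\\ and the square-root barrier}
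\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for every system of $r$ diagonal quartic equations in more than $8r+8\sqrt{3r}$ variables whose coefficient matrix has no vanishing $r\times r$ minor. The leading coefficient $8$, which replaces $12$, is the one dictated by square-root cancellation. The same leading coefficient is obtained for solutions in primes. In degree $k\ge 4$ the method requires $(2^{k-1}+o(1))r$ variables.
\end{abstract}
\maketitle

\section{Introduction}
Since the work of Davenport and Lewis \cite{DL1969}, the circle method has been the main tool for counting the integral solutions of a system
\begin{equation}\label{1.1}
\sum_{j=1}^s c_{ij}x_j^k=0\quad (1\le i\le r)
\end{equation}
with integral coefficients. Call the matrix $(c_{ij})$ {\it highly non-singular} if $s\ge r$ and any $r$ of its columns are linearly independent. For such matrices, and for $s$ large enough, the number $N_k(P)$ of integral solutions in $[-P,P]^s$ satisfies
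\begin{equation}\label{1.2}
N_k(P)=\calC P^{s-kr}+O(P^{s-kr-\del}),
\end{equation}
where $\del>0$ and $\calC$ is the product of the local densities. Square-root cancellation in the underlying Weyl sums would deliver (\ref{1.2}) for $s>2kr$. For cubic systems, Br\"udern and Wooley came within two variables of this threshold in \cite{BW2002}, and they attained it for the Hasse principle in \cite{BW2016}. For quartic systems their work \cite{BW2002} requires $s>12r+4$. We show that in degree four, too, the threshold is reached asymptotically.

\begin{theorem}\label{theorem1.1}
Let $k=4$ and $s>8r+8\sqrt{3r}$, and suppose that $(c_{ij})$ is highly non-singular. Then {\rm (\ref{1.2})} holds. The constant $\calC$ is positive provided that {\rm (\ref{1.1})} has a non-zero solution in $\dbR$ and in every $\dbQ_p$.
\end{theorem}

This is the first case of a result for all $k\ge 4$. Throughout, we write
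\begin{equation}\label{1.3}
\lam=2^{k-2}\quad \text{and}\quad \Delta=\tfrac{1}{2}k\sqrt{(1-1/\lam)r}.
\end{equation}
Thus $\lam=4$ and $\Delta=\sqrt{3r}$ when $k=4$.

\begin{theorem}\label{theorem1.2}
Let $k\ge 4$ and $s>2\lam(r+\Delta)$, and suppose that $(c_{ij})$ is highly non-singular. Then the conclusions of Theorem \ref{theorem1.1} hold.
\end{theorem}

No use is made of smooth numbers, and so the variables may be restricted to primes. Let $N_k^*(P)$ be the number of solutions of (\ref{1.1}) in primes $x_j\le P$, each counted with weight $(\log x_1)\cdots(\log x_s)$.

\begin{theorem}\label{theorem1.3}
Let $k\ge 4$ and $s>2\lam(r+3\Delta)$, and suppose that $(c_{ij})$ is highly non-singular. Then for every $A>0$ one has
$$N_k^*(P)=\calC^*P^{s-kr}+O\bigl(P^{s-kr}(\log P)^{-A}\bigr),$$
where $\calC^*$ is the corresponding product of local densities. It is positive provided that {\rm (\ref{1.1})} is soluble in positive real numbers, and in $p$-adic units for every prime $p$.
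\end{theorem}

In general degree, the condition in \cite{BW2002} is $s>(3r+1)2^{k-2}$. Theorem \ref{theorem1.1} improves on this for every $r\ge 10$. For few equations, more is known by special methods. Br\"udern and Wooley obtain the asymptotic formula for two quartic equations in $26$ variables \cite{BW2023}, and the Hasse principle for three in $32$ variables \cite{BW2018}. Brandes and Wooley \cite{BrW2021} reach the square-root barrier for certain systems containing many quadratic equations. The recent linear bounds in Waring's problem of Chow and Dietmann \cite{CD2026} and Davidson \cite{Dav2026}, the latter of whom also treats systems, concern variables with many small prime factors. They give neither (\ref{1.2}) nor solutions in primes.

Our results fall short of the ideal condition $s>2kr$ in two respects. For $k=4$ a term of order $\sqrt r$ remains. For $k\ge 5$ the leading coefficient exceeds $2k$, and for $k\ge 7$ one does better with Vinogradov's mean value theorem, which needs about $k^2$ variables per equation (see \cite[\S14]{Woo2019}). Our mean value estimates are elementary and effective. In particular, they owe nothing to the recently announced proof \cite{OAI2026} of Vojta's conjecture.

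All three theorems rest on one estimate, which is valid for every coefficient matrix. Let $\bfc_1,\ldots,\bfc_t$ lie in a vector space over $\dbQ$, and let $U(P;\bfc_1,\ldots,\bfc_t)$ be the number of integral solutions of
$$\sum_{j=1}^t(x_j^k-y_j^k)\bfc_j={\mathbf 0},\qquad 0\le x_j,y_j\le P.$$
Form a random subset $J$ of $\{1,\ldots,t\}$ by including each index independently with probability $1/\lam$. Let $\rho(\bfc_1,\ldots,\bfc_t)$ be the expected dimension of the span of the vectors $\bfc_j$ with $j\in J$.

\begin{theorem}\label{theorem1.4}
When $k\ge 4$, one has
$$U(P;\bfc_1,\ldots,\bfc_t)\ll P^{2t-k\rho(\bfc_1,\ldots,\bfc_t)+\eps},$$
with an implied constant depending only on $k$, $t$ and $\eps$.
\end{theorem}

When $k=4$ and the $\bfc_j$ are the columns of a highly non-singular $r\times 4r$ matrix, this gives $U\ll P^{4r+\sqrt{3r}+\eps}$. The diagonal solutions alone number more than $P^{4r}$.

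As in \cite{BW2002,BW2016}, we remove variables from the system one pair at a time, and compare it with two smaller systems, one of which has an equation fewer. In those papers the comparison comes from Weyl differencing applied to an exponential sum. We apply the differencing to a graph. Its vertices form a set $\calA$ of integers, and its edges are the pairs of vertices whose difference has the shape $x^k-y^k$. If $\del_j$ is the density of edges after $j$ differencing steps, then the analogue of the classical argument reads
$$\del_j^2\ll \del_{j+1}+P^{-1}.$$
In the graph, however, only the edges actually present contribute to the diagonal in Cauchy's inequality, and one obtains
$$\del_j^2\ll \del_{j+1}+P^{-2}.$$
In degree four this gain is exactly what is needed. Counting the diagonal in this way goes back to K\H ov\'ari, S\'os and Tur\'an \cite{KST1954}. The outcome is an $\ell^p$-improving inequality of the kind studied in \cite{HKLMY2020}. The idea of proving such inequalities by counting paths underlies Christ's method of refinements \cite{Chr1998}, a discrete form of which is developed by Dendrinos, Hughes and Vitturi \cite{DHV2022}.

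We prove this inequality in \S2, and deduce Theorem \ref{theorem1.4} in \S3. The circle method is applied in \S4, where integers and primes are treated together.

We take $P$ to be a large natural number, and assume that $k\ge 4$. Statements involving $\eps$ hold for every $\eps>0$, and the value of $\eps$ may change from line to line. In \S2 and in the proof of Theorem \ref{theorem1.4}, implied constants depend only on $k$, $t$ and $\eps$. Later they may also depend on the system. We put $e(z)=e^{2\pi iz}$, write $\|\alp\|$ for the distance from $\alp$ to the nearest integer, and use $\oint$ for integration over $[0,1)^r$.

\section{An auxiliary inequality}
For a finitely supported function $u:\dbZ\rightarrow[0,\infty)$, put
$$Tu(n)=\sum_{0\le x\le P}u(n-x^k).$$
The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are taken with respect to counting measure. Our aim in this section is to bound $\|Tu\|_2$ in terms of $\|u\|_1$ and $\|u\|_2$.

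We need some notation for differencing. When $1\le j\le k-1$ and $\bfh\in\dbZ^j$, define $\Psi_j(x;\bfh)$ by
$$\Psi_1(x;h)=(x+h)^k-x^k,\qquad
\Psi_{j+1}(x;\bfh,h')=\Psi_j(x+h';\bfh)-\Psi_j(x;\bfh).$$
Call the pair $(x,\bfh)\in\dbZ\times\dbZ^j$ {\it admissible} if $h_1\cdots h_j\ne 0$ and $0\le x+\bfome\cdot\bfh\le P$ for all $\bfome\in\{0,1\}^j$. This forces $1\le |h_i|\le P$ for each $i$.

\begin{lemma}\label{lemma2.1}
Let $1\le j\le k-1$. Uniformly in $m\in\dbZ$, there are $O(P^\eps)$ admissible pairs $(x,\bfh)$ with $\Psi_j(x;\bfh)=m$.
\end{lemma}

\begin{proof}
One has
$$\Psi_j(x;\bfh)=\frac{k!}{(k-j)!}\,h_1\cdots h_j\int_{[0,1]^j}(x+\bft\cdot\bfh)^{k-j}\d\bft .$$
For an admissible pair, the integrand is non-negative and not identically zero. We may therefore suppose that $0<|m|\ll P^k$. Each $h_i$ divides $\Psi_j(x;\bfh)$, so the divisor estimate leaves $O(P^\eps)$ choices for $\bfh$. For each of these, $x$ is a root of a polynomial of degree $k-j\ge 1$.
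\end{proof}

We first consider indicator functions.

\begin{lemma}\label{lemma2.2}
Let $\calA$ be a set of $A$ integers. Then
$$\|T1_\calA\|_2^2\ll P^{2-k/\lam+\eps}A^{1+1/\lam}.$$
\end{lemma}

\begin{proof}
We may suppose that $A\ge 1$. For $1\le j\le k-1$, let $E_j$ be the number of triples $(v,x,\bfh)$ in which $(x,\bfh)\in\dbZ\times\dbZ^j$ is admissible, and both $v$ and $v+\Psi_j(x;\bfh)$ lie in $\calA$. Put
$$\del_j=\frac{E_j}{A(2P)^{j+1}}.$$
The quantity $\|T1_\calA\|_2^2$ counts the solutions of $v+y^k=v'+x^k$ with $v,v'\in\calA$ and $0\le x,y\le P$. On separating those with $x=y$, we find that
\begin{equation}\label{2.1}
\|T1_\calA\|_2^2=(P+1)A+E_1.
\end{equation}
There are $A^2$ choices for the pair $v$, $v+\Psi_j(x;\bfh)$. Hence Lemma \ref{lemma2.1} gives $E_j\ll P^\eps A^2$, that is,
\begin{equation}\label{2.2}
\del_j\ll AP^{\eps-j-1}\quad (1\le j\le k-1).
\end{equation}

Now let $1\le j\le k-2$, and write $m(v,\bfh)$ for the number of $x$ such that $(v,x,\bfh)$ is counted by $E_j$. Given two distinct such values $x$ and $x'$, put
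$$v'=v+\Psi_j(x;\bfh)\quad\text{and}\quad h'=x'-x.$$
Then $v'\in\calA$, the pair $(x,(\bfh,h'))$ is admissible, and
$$v'+\Psi_{j+1}(x;\bfh,h')=v+\Psi_j(x';\bfh)\in\calA.$$
Thus $(v',x,(\bfh,h'))$ is counted by $E_{j+1}$, and it determines $v$, $\bfh$, $x$ and $x'$. There are at most $A(2P)^j$ pairs $(v,\bfh)$ with $m(v,\bfh)\ne0$, so Cauchy's inequality yields
$$E_{j+1}\ge\sum_{v,\bfh}m(v,\bfh)\bigl(m(v,\bfh)-1\bigr)\ge\frac{E_j^2}{A(2P)^j}-E_j.$$
In other words, $\del_{j+1}\ge\del_j^2-\del_j/(2P)$. It follows that
\begin{equation}\label{2.3}
\del_j\le P^{-1}\quad\text{or}\quad\del_j^2\le 2\del_{j+1}.
\end{equation}

Write $\tet_j=2^{j+1-k}$. We prove by downward induction on $j$ that
\begin{equation}\label{2.4}
\del_j\ll P^\eps(AP^{-k})^{\tet_j}\quad(1\le j\le k-1).
\end{equation}
The case $j=k-1$ is contained in (\ref{2.2}). Suppose that $j\le k-2$. If the second alternative in (\ref{2.3}) holds, then (\ref{2.4}) follows from the bound for $\del_{j+1}$. If the first holds, then we combine it with (\ref{2.2}) to obtain
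$$\del_j\le P^{\tet_j-1}\del_j^{\tet_j}\ll P^{\eps-1-j\tet_j}A^{\tet_j}.$$
Since $k-j\le 2^{k-j-1}$, one has $1+j\tet_j\ge k\tet_j$, and (\ref{2.4}) follows again.

As $\tet_1=1/\lam$, the case $j=1$ of (\ref{2.4}) shows that $E_1\ll P^{2-k/\lam+\eps}A^{1+1/\lam}$. The term $(P+1)A$ in (\ref{2.1}) obeys the same bound, because $k\le\lam$ when $k\ge4$.
\end{proof}

\begin{lemma}\label{lemma2.3}
For every finitely supported function $u:\dbZ\rightarrow[0,\infty)$, one has
$$\|Tu\|_2^2\ll P^{2-k/\lam+\eps}\bigl(\|u\|_2^2\bigr)^{1-1/\lam}\bigl(\|u\|_1^2\bigr)^{1/\lam}.$$
\end{lemma}

\begin{proof}
Both sides are homogeneous of degree two, so we may rescale a non-zero $u$ to arrange that $\|u\|_1=\|u\|_2^2=M$, say. For $i\in\dbZ$, let $\calA_i$ be the set on which $2^i<u\le 2^{i+1}$. It has at most $M\min\{2^{-i},4^{-i}\}$ elements. By the triangle inequality and Lemma \ref{lemma2.2},
\begin{align*}
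\|Tu\|_2&\le\sum_{i\in\dbZ}2^{i+1}\|T1_{\calA_i}\|_2\\
&\ll\bigl(P^{2-k/\lam+\eps}M^{1+1/\lam}\bigr)^{1/2}
\Bigl(\sum_{i\ge0}2^{-i/\lam}+\sum_{i<0}2^{i(1-1/\lam)/2}\Bigr).
\end{align*}
Both series converge, and the lemma follows.
\end{proof}

\section{Deletion and contraction}
We apply Lemma \ref{lemma2.3} to a representation function, restricted to the lines parallel to one of the coefficient vectors. The $\ell^2$-norms then count solutions of the system from which this vector has been deleted. The $\ell^1$-norms count solutions modulo this vector.

\begin{proof}[Proof of Theorem \ref{theorem1.4}]
We use induction on $t$, the case $t=0$ being trivial. Let $\bfc_1,\ldots,\bfc_t$ lie in the vector space $V$. Write $U$ and $\rho$ for the quantities attached to these vectors, and $U'$ and $\rho'$ for those attached to $\bfc_1,\ldots,\bfc_{t-1}$. If $\bfc_t={\mathbf 0}$, then $U=(P+1)^2U'$ and $\rho=\rho'$, and the inductive step is immediate.

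Suppose then that $\bfc_t\ne{\mathbf 0}$. Let $U''$ and $\rho''$ be the quantities attached to the images of $\bfc_1,\ldots,\bfc_{t-1}$ in $V/\dbQ\bfc_t$. By distinguishing whether or not the random set $J$ contains $t$, we see that
\begin{equation}\label{3.1}
\rho=(1-1/\lam)\rho'+(1+\rho'')/\lam.
\end{equation}

For $\bfa\in V$, let $R(\bfa)$ be the number of solutions of
$$x_1^k\bfc_1+\ldots+x_{t-1}^k\bfc_{t-1}=\bfa,\qquad 0\le x_j\le P.$$
Now let $\bfa$ run over a set of representatives for $V/\dbZ\bfc_t$, and put $u_\bfa(n)=R(\bfa+n\bfc_t)$ for $n\in\dbZ$. All but finitely many of these functions vanish identically. The number of representations of $\bfa+n\bfc_t$ in the form $x_1^k\bfc_1+\ldots+x_t^k\bfc_t$ is $Tu_\bfa(n)$, whence
$$U=\sum_\bfa\|Tu_\bfa\|_2^2\quad\text{and}\quad U'=\sum_\bfa\|u_\bfa\|_2^2.$$
Further, the sum $\sum_\bfa\|u_\bfa\|_1^2$ counts the choices of $x_j,y_j$ for which
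$$\sum_{j=1}^{t-1}(x_j^k-y_j^k)\bfc_j\in\dbZ\bfc_t,$$
and so it is at most $U''$. Lemma \ref{lemma2.3} and H\"older's inequality therefore give
$$U\ll P^{2-k/\lam+\eps}(U')^{1-1/\lam}(U'')^{1/\lam}.$$
By the inductive hypothesis, $U'\ll P^{2t-2-k\rho'+\eps}$ and $U''\ll P^{2t-2-k\rho''+\eps}$. In view of (\ref{3.1}), we conclude that $U\ll P^{2t-k\rho+\eps}$.
\end{proof}

From now on $(c_{ij})$ is a fixed highly non-singular integral $r\times s$ matrix, with columns $\bfc_1,\ldots,\bfc_s$. We put $\gam_j=\gam_j(\bfalp)=\bfc_j\cdot\bfalp$, and introduce the sums
$$f(\alp)=\sum_{|x|\le P}e(\alp x^k)\quad\text{and}\quad g(\alp)=\sum_{p\le P}(\log p)e(\alp p^k).$$

\begin{corollary}\label{corollary3.1}
Let $F$ be either $f$ or $g$, and let $K\subseteq\{1,\ldots,s\}$ have $2\lam r$ elements. Then
$$\oint\prod_{j\in K}|F(\gam_j)|\d\bfalp\ll P^{2\lam r-kr+\Delta+\eps}.$$
\end{corollary}

\begin{proof}
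Put $t=\lam r$. By Schwarz's inequality and a relabelling, it is enough to bound the integral of $|F(\gam_1)\cdots F(\gam_t)|^2$. By orthogonality, this is a weighted count of solutions. When $F=g$, it is at most $(\log P)^{2t}U(P;\bfc_1,\ldots,\bfc_t)$. When $F=f$, put $f_0(\alp)=\sum_{0\le x\le P}e(\alp x^k)$. The count does not decrease if $f(\alp)$ is replaced by $f_0(\alp)+f_0((-1)^k\alp)$, and this sum has modulus at most $2|f_0(\alp)|$. So in this case the integral is at most $4^tU(P;\bfc_1,\ldots,\bfc_t)$.

Since the matrix is highly non-singular, the vectors indexed by $J$ span a space of dimension $\min\{|J|,r\}$. The random variable $|J|$ is binomial, with mean $r$ and variance $(1-1/\lam)r$. Hence, by (\ref{1.3}),
$$r-\rho(\bfc_1,\ldots,\bfc_t)={\mathbb E}\max\{r-|J|,0\}
=\tfrac12{\mathbb E}\bigl|r-|J|\bigr|\le\Delta/k,$$
and the conclusion follows from Theorem \ref{theorem1.4}.
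\end{proof}

\section{The Hardy--Littlewood method}
We prove Theorems \ref{theorem1.2} and \ref{theorem1.3} together. For the former we put
$$F=f,\quad\sig=1/(2\lam),\quad L=1,$$
and for the latter
$$F=g,\quad\sig=1/(6\lam),\quad L=(\log P)^{c},$$
where $c$ is a sufficiently large constant. In either case, the hypothesis on $s$ says that the integer $m=s-2\lam r$ satisfies
\begin{equation}\label{4.1}
m\sig>\Delta.
\end{equation}
By orthogonality, the quantity to be evaluated is
$$N=\oint F(\gam_1)\cdots F(\gam_s)\d\bfalp .$$

We measure the quality of rational approximations to $\alp$ by
$$H(\alp)=\min_{q\in\dbN}\bigl(q+P^k\|q\alp\|\bigr).$$
The set of $\alp\in[0,1)$ with $H(\alp)\le Q$ has measure at most $2Q^2P^{-k}$. Put $\tau=1/(kr)$. A dyadic dissection then shows, for $Q\ge1$, that
\begin{equation}\label{4.2}
\int_{\{\alp\in[0,1):\,H(\alp)\ge Q\}}H(\alp)^{-2-\tau}\d\alp\ll P^{-k}Q^{-\tau}.
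\end{equation}

\begin{lemma}\label{lemma4.1}
Uniformly in $\alp$, one has $F(\alp)\ll P^{1-\sig+\eps}+LPH(\alp)^{-1/k}$.
\end{lemma}

\begin{proof}
First let $F=f$. Choose coprime integers $a$ and $q$ with $1\le q\le P^{k-1}$ and $|q\alp-a|\le P^{1-k}$. If $q>P$, then $f(\alp)\ll P^{1-\sig+\eps}$ by Weyl's inequality \cite[Lemma 2.4]{Vau1997}. If $q\le P$, then \cite[Theorems 4.1, 4.2 and 7.3]{Vau1997} give
$$f(\alp)\ll P(q+P^k|q\alp-a|)^{-1/k}+P^{1/2+\eps},$$
and this suffices.

For $F=g$ we use Kumchev's estimate \cite[Theorem 3]{Kum2006}, whose exponent for $k\ge4$ is $\frac23\cdot2^{-k}=\sig$. Together with Dirichlet's theorem, it shows that for each $\alp$ and each $Y\ge2$ there is a natural number $q$ with
$$\sum_{Y\le p<2Y}e(\alp p^k)\ll Y^{1-\sig+\eps}+
\frac{q^\eps Y(\log Y)^{O(1)}}{(q+Y^k\|q\alp\|)^{1/2}}.$$
When $Y\le P$ one has $q+Y^k\|q\alp\|\ge(Y/P)^kH(\alp)$. Since $1/k<1/2$, the last term is then $\ll P(\log P)^{O(1)}H(\alp)^{-1/k}$. Dyadic dissection and partial summation complete the proof.
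\end{proof}

We shall use the following observation three times. Suppose that $K$ is a set of at least $2kr+1$ indices, and that $z_j\ge1$ for $j\in K$. By considering the $r$ smallest of the $z_j$, one sees that
\begin{equation}\label{4.3}
\prod_{j\in K}z_j^{-1/k}\le\sum_{\substack{I\subseteq K\\ |I|=r}}\ \prod_{j\in I}z_j^{-2-\tau}.
\end{equation}

Let $Q$ be a parameter tending to infinity with $P$, put $X=Q^{r+1}$, and suppose that $X\le P^{1/(2r+4)}$. We identify $[0,1)^r$ with $(\dbR/\dbZ)^r$. The major arcs $\grP$ are the union of the boxes
$$\{\bfxi+P^{-k}\bfbet:\ \bfbet\in[-X,X]^r\},$$
where $\bfxi$ runs over the elements of $(\dbQ/\dbZ)^r$ of order at most $X$. These boxes are disjoint, and their total measure is $O(X^{2r+1}P^{-kr})$. Let $\grp$ be the complement of $\grP$.

\begin{lemma}\label{lemma4.2}
There is a number $\del>0$ such that
$$\int_\grp|F(\gam_1)\cdots F(\gam_s)|\d\bfalp\ll P^{s-kr}(P^{-\del}+L^sQ^{-\tau}).$$
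\end{lemma}

\begin{proof}
By (\ref{4.1}), we may fix $\sig'<\sig$ with $m\sig'>\Delta$. Call the index $j$ {\it small} at $\bfalp$ if $|F(\gam_j)|\le P^{1-\sig'}$. Consider first the points at which at least $m$ indices are small. We sum over the possible sets of $m$ such indices, and apply Corollary \ref{corollary3.1} to the remaining $2\lam r$. The contribution of these points is
$$\ll P^{m(1-\sig')}P^{2\lam r-kr+\Delta+\eps}\ll P^{s-kr-\del}.$$

At any other point, at least $2\lam r+1\ge2kr+1$ indices are not small. For each of these, Lemma \ref{lemma4.1} gives $F(\gam_j)\ll LPH(\gam_j)^{-1/k}$. We bound the other factors by $O(P)$, and deduce from (\ref{4.3}) that
$$F(\gam_1)\cdots F(\gam_s)\ll L^sP^s\sum_{|I|=r}\ \prod_{j\in I}H(\gam_j)^{-2-\tau}.$$
Fix $I$, and let $D\ne0$ be the determinant of the columns indexed by $I$. Suppose that $H(\gam_j)\le Q$ for all $j\in I$. Then there are $q_j\le Q$ with $\|q_j\gam_j\|\le QP^{-k}$. Put $q=|D|\prod_{j\in I}q_j$. Each $D\alp_i$ is an integral linear combination of the $\gam_j$ with $j\in I$, so that
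$$q\ll Q^r\quad\text{and}\quad\|q\alp_i\|\ll Q^rP^{-k}\quad(1\le i\le r).$$
As $Q$ is large, this implies that $\bfalp\in\grP$. Hence on $\grp$ one has $H(\gam_j)>Q$ for some $j\in I$. The map $\bfalp\mapsto(\gam_j)_{j\in I}$ preserves Haar measure on $(\dbR/\dbZ)^r$, and so (\ref{4.2}) yields
$$\int_\grp\prod_{j\in I}H(\gam_j)^{-2-\tau}\d\bfalp\ll P^{-kr}Q^{-\tau}.$$
The lemma follows on summing over $I$.
\end{proof}

It remains to treat the major arcs. For $\xi\in\dbQ/\dbZ$ of order $d(\xi)$, let $S(\xi)$ be the mean of $e(\xi x^k)$ over all residues $x$ modulo $d(\xi)$ if $F=f$, and over the reduced residues if $F=g$. This mean is unchanged when the modulus is replaced by a multiple. Let $B$ be the interval $[-1,1]$ if $F=f$, and $[0,1]$ if $F=g$, and put
$$w(\bet)=\int_Be(\bet y^k)\d y.$$
By \cite[Theorems 4.2 and 7.3]{Vau1997} and \cite[Lemma 8.5]{Hua1965}, one has in both cases
\begin{equation}\label{4.4}
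S(\xi)\ll d(\xi)^{-1/k}\quad\text{and}\quad w(\bet)\ll(1+|\bet|)^{-1/k}.
\end{equation}
The singular series and the singular integral are
$$\grS=\sum_{\bfxi\in(\dbQ/\dbZ)^r}\prod_{j=1}^sS(\gam_j(\bfxi))\quad\text{and}\quad
\grJ=\int_{\dbR^r}\prod_{j=1}^sw(\gam_j(\bfbet))\d\bfbet .$$
Write $\grS(X)$ for the sum restricted to $\bfxi$ of order at most $X$, and $\grJ(X)$ for the integral restricted to $[-X,X]^r$.

\begin{lemma}\label{lemma4.3}
Both $\grS$ and $\grJ$ converge absolutely, and
$$\grS(X)\grJ(X)=\grS\grJ+O(Q^{-\tau}).$$
Under the relevant local solubility hypotheses, one has $\grS\grJ>0$.
\end{lemma}

\begin{proof}
By (\ref{4.3}) and (\ref{4.4}), the general term of $\grS$ is
$$\ll\sum_{|I|=r}\ \prod_{j\in I}d(\gam_j(\bfxi))^{-2-\tau}.$$
For each $I$, with $D$ as above, the map $\bfxi\mapsto(\gam_j(\bfxi))_{j\in I}$ is $|D|$-to-one on $(\dbQ/\dbZ)^r$. The order of $\bfxi$ divides $D\prod_{j\in I}d(\gam_j(\bfxi))$, so if it exceeds $X$ then $d(\gam_j(\bfxi))>Q$ for some $j\in I$. There are at most $q$ elements of order $q$ in $\dbQ/\dbZ$. It follows that $\grS$ converges absolutely, and that $\grS-\grS(X)\ll Q^{-\tau}$. In the same way, the integrand of $\grJ$ is
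$$\ll\sum_{|I|=r}\ \prod_{j\in I}(1+|\gam_j(\bfbet)|)^{-2-\tau}.$$
A linear change of variables shows that $\grJ$ converges absolutely, and that $\grJ-\grJ(X)\ll X^{-1}$.

Any $r$ columns of $(c_{ij})$ are independent. A non-zero solution of (\ref{1.1}) over $\dbR$ or $\dbQ_p$ therefore has more than $r$ non-zero coordinates, and so is non-singular. By the Chinese remainder theorem, $\grS$ is the absolutely convergent product of the densities
$$\chi_p=\lim_{h\rightarrow\infty}p^{hr}\mu(p^h).$$
Here $\mu(p^h)$ is the proportion of $s$-tuples of residues, or of reduced residues when $F=g$, that satisfy (\ref{1.1}) modulo $p^h$. The hypotheses and Hensel's lemma give $\chi_p>0$ for every $p$, whence $\grS>0$.

Finally, consider the image of Lebesgue measure on $B^s$ under the map $\bfx\mapsto x_1^k\bfc_1+\ldots+x_s^k\bfc_s$. Its Fourier transform is integrable, so it has a continuous density, whose value at the origin is $\grJ$. By homogeneity, the hypotheses provide a non-singular solution in the interior of $B^s$. The implicit function theorem then shows that the density is bounded below by a positive constant near the origin. Thus $\grJ>0$.
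\end{proof}

Suppose now that $d(\xi)\le X$ and $\bet\ll X$. By dividing the summation into residue classes and summing by parts, one finds that
\begin{equation}\label{4.5}
F(\xi+P^{-k}\bet)=PS(\xi)w(\bet)+O(PE).
\end{equation}
Here one may take $E=X^2/P$ when $F=f$. When $F=g$ and $X$ is a fixed power of $\log P$, the Siegel--Walfisz theorem allows $E$ to be any fixed negative power of $\log P$. We apply (\ref{4.5}) to each factor $F(\gam_j)$ and integrate over $\grP$. In combination with Lemmata \ref{lemma4.2} and \ref{lemma4.3}, this gives
$$P^{kr-s}N=\grS\grJ+O\bigl(X^{2r+1}E+P^{-\del}+L^sQ^{-\tau}\bigr).$$

When $F=f$, we choose $Q$ so that $X=P^{1/(2r+4)}$. Each error term is then a negative power of $P$, and Theorem \ref{theorem1.2} follows with $\calC=\grS\grJ$. Theorem \ref{theorem1.1} is its case $k=4$. When $F=g$, we choose $Q=(\log P)^{(cs+A)/\tau}$ and $E=X^{-2r-1}(\log P)^{-A}$. The error is then $O((\log P)^{-A})$, and Theorem \ref{theorem1.3} follows with $\calC^*=\grS\grJ$.

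\end{document}
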